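\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Nonlinear Landau damping for Riesz and multi-species Coulomb plasmas in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping on $\R^d\times\R^d$, $d\ge1$, for the Vlasov--Riesz system with unscreened interaction symbol $|k|^{-\alpha}$ and any number of species. The equilibrium is analytic and Penrose stable, with a tail of order $|v|^{-d-a}$, $a\ge1$. The perturbation is small and analytic. We require $a\alpha<d$, or less for neutral perturbations. In particular, the Poisson equilibrium is asymptotically stable for every repulsive potential $|x|^{-s}$, $0<s<d$. The result also applies to electron--ion plasmas in $\R^3$ and to the two-dimensional electron gas. The proof combines the linearized energy identity with a Fourier weight under which free transport is smoothing.
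\end{abstract}

\section{Introduction}

We study the long-time behavior of the Vlasov--Riesz system with $N$ species,
\begin{equation}\label{VR}
\begin{cases}
\partial_t\mathbf f_j+v\cdot\nabla_x\mathbf f_j+c_jE\cdot\nabla_v\mathbf f_j=0,\qquad 1\le j\le N,\\
E=-\nabla|\nabla|^{-\alpha}\rho,\qquad \rho=\sum_jq_j\int_{\R^d}\mathbf f_j\,dv-\rho_*,
\end{cases}
\end{equation}
for $x,v\in\R^d$ and $\alpha>0$. The species $j$ has charge $q_j\ne0$ and mass $m_j>0$, and $c_j=q_j/m_j$. The constant $\rho_*$ is a background charge, which may be zero. For $\alpha<d$ the pair potential is a multiple of $|x|^{\alpha-d}$. The case $\alpha=2$ is the Vlasov--Poisson system. The case $(d,\alpha)=(2,1)$ describes electrons that move in a plane and repel through the potential $1/|x|$, see \cite{Fe}.

Global classical solutions for $\alpha=2$, $d=3$ were constructed in \cite{BD,LP,Pf}. For other exponents, see \cite{CJ} for the local theory and \cite{HK,HX} for the dynamics near vacuum. We are interested in solutions close to homogeneous states $\mu_j(v)$ with $\sum_jq_j\int\mu_j=\rho_*$. Setting $\mathbf f_j=\mu_j+f_j$, we obtain
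\begin{equation}\label{eq}
\begin{cases}
\partial_tf_j+v\cdot\nabla_xf_j+c_jE\cdot\nabla_v\mu_j=-c_jE\cdot\nabla_vf_j,\\
E=-\nabla|\nabla|^{-\alpha}\rho,\qquad\rho=\sum_jq_j\int f_j\,dv,\qquad f_j|_{t=0}=f_{j,0}.
\end{cases}
\end{equation}

On the torus, decay of the field for such perturbations was proved by Mouhot and Villani \cite{MV}; see also \cite{BMM16,GNR}. In the whole space it holds for screened interactions \cite{BMM18,HNR1,HNX}, also with two species \cite{WXX}. Without screening, the dispersion function has zeros that approach the imaginary axis as $k\to0$. The resulting plasma oscillations are only weakly damped. Their linear theory for $\alpha=2$ is developed in \cite{GS,BMM22,HNR2,IPWW2,Ng}.

The first nonlinear result without screening is due to Ionescu, Pausader, Wang and Widmayer \cite{IPWW1}, for the Poisson equilibrium in $\R^3$. Nguyen, Wei and Zhang \cite{NWZ} gave a short proof for neutral data, and Ionescu and Nguyen \cite{IN} treated neutral data in $\R^2$. These three papers concern one species and $\alpha=2$, and they use an explicit Green function. A recent preprint \cite{Max}, of which we know only the title, addresses the Maxwellian for the Vlasov--Poisson system in $\R^3$. We are not aware of a nonlinear damping theorem in the whole space for any Riesz exponent $\alpha\ne2$, or for several unscreened species.

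We treat both problems, for equilibria with algebraic tails. The main cases are the following.
\begin{itemize}
\item \emph{Riesz gases.} In every dimension, the Poisson equilibrium $C_d\la v\ra^{-d-1}$ is asymptotically stable for all $0<\alpha<d$. For neutral perturbations the range is $0<\alpha<d+1$, which includes the logarithmic gas.
\item \emph{Electron--ion plasmas in $\R^3$.} Damping holds for arbitrary masses and tails $|v|^{-3-a}$ with $1\le a<3/2$, or $1\le a<2$ for neutral perturbations. Only one species needs such a tail. The others may be Maxwellian.
\item \emph{The planar electron gas.} Damping holds for tails $|v|^{-2-a}$ with $1\le a<2$, or $1\le a<5/2$ for neutral perturbations. The second range contains equilibria of finite temperature.
\end{itemize}
There are two restrictions. Our perturbations are analytic, while \cite{IPWW1,NWZ,IN} need only finitely many derivatives. Also, a plasma in which every species is Maxwellian is not covered.

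To state the hypotheses, put $\mu=\sum_jq_jc_j\mu_j$ and $\hat\mu(\xi)=\int e^{-i\xi\cdot v}\mu\,dv$. For a unit vector $e$ let
\[
\mu_e(z)=\int_{v\cdot e=z}\mu,\qquad \chi_e(\zeta)=\int_0^\infty e^{-\zeta\tau}\tau\hat\mu(\tau e)\,d\tau .
\]
We fix $a\ge1$ and $0<\lambda\le1$, and assume the following for all $e$.
\begin{itemize}
\item[(H1)] Each $\mu_j\ge0$ extends holomorphically to $\{|\Im v|<\lambda\}$, where $|\nabla^i\mu_j(v)|\lesssim\la\Re v\ra^{-d-a-i}$ for $i=0,1,2$.
\item[(H2)] There is $z_0\ge 1$ such that $-z\mu_e'(z)\gtrsim|z|^{-a-1}$ for $|z|\ge z_0$, uniformly in $e$.
\item[(H3)] (Penrose condition.) $\chi_e(\zeta)\notin(-\infty,0]$ for $\Re\zeta\ge0$.
\end{itemize}
No symmetry is required. By Lemma \ref{disp}, the hypotheses hold if each $\mu_j$ is a centered Maxwellian or a kappa distribution $C_j(1+|v|^2/T_j)^{-(d+a_j)/2}$, and $\min a_j=a$.

The data are real functions that extend holomorphically to $\{|\Im x|,|\Im v|<\lambda\}$. We measure them by
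\[
[f_0]=\sum_j\sup_{|\Im x|,|\Im v|<\lambda}\la\Re x\ra^{d+2}\la\Re v\ra^{d+a+1}|f_{j,0}(x,v)|,
\]
and call them neutral if $\sum_jq_j\iint f_{j,0}=0$. Set
\[
\beta=1-\frac\alpha2,\qquad p=1+\frac{(a-1)\alpha}2,\qquad
n=\begin{cases}0&\text{for general data},\\ \min(1,\alpha/2)&\text{for neutral data}.\end{cases}
\]

\begin{theorem}\label{main}
Let $d\ge1$ and $\alpha>0$. Assume (H1)--(H3) and
\begin{equation}\label{range}
a\alpha<d+n .
\end{equation}
For every small $\kappa_0>0$ there are $\epsilon_0,\delta>0$ such that, if $[f_0]\le\epsilon_0$, then \eqref{eq} has a global classical solution satisfying, for $t\ge0$ and $i=0,1$,
\begin{align}
|\hat\rho(t,k)|&\lesssim[f_0]\,|k|^{n-\kappa_0}\exp\big(-\delta|k|\la t\ra^{1/p-\kappa_0}\big),\label{dec1}\\
\|\nabla^iE(t)\|_{L^\infty}&\lesssim[f_0]\,\la t\ra^{-(d+1-\alpha+n+i)/p+\kappa_0}.\label{dec2}
\end{align}
It is the only mild solution that is small in the norm $\cX$ of Section \ref{sec3}. If moreover $a\alpha<d+n-\beta$, which is automatic for $\alpha\ge2$, then there are bounded functions $f_{j,\infty}$ and $c>0$ such that
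\begin{equation}\label{scat}
|f_j(t,x+tv,v)-f_{j,\infty}(x,v)|\lesssim[f_0]\la v\ra\la t\ra^{-c}.
\end{equation}
\end{theorem}

For $d=3$, $\alpha=2$ and $a=1$, \eqref{dec2} gives the rates $t^{-2+\kappa_0}$ of \cite{IPWW1} and $t^{-3+\kappa_0}$ of \cite{NWZ}. For $a=1$ and $d\ge2$, \eqref{scat} holds for all $0<\alpha<d$. Thus the particles scatter freely even for potentials that decay more slowly than $1/|x|$.

For the Poisson equilibrium we also identify the leading term. It shows that the $L^2$ decay rate $t^{-d/2}$ of the density cannot be improved when the total charge is nonzero.

\begin{theorem}\label{poisson}
Let $N=q_1=m_1=1$, $\hat\mu(\xi)=e^{-|\xi|}$ and $0<\alpha<d$. There is $c>0$ such that, if $[f_0]$ is small enough, then for $t\ge1$
\[
\Big\|\hat\rho(t,k)-e^{-t|k|}\cos(t|k|^\beta)\iint f_0\Big\|_{L^2_k}\lesssim[f_0]\,t^{-d/2-c}.
\]
\end{theorem}

Let $\xi$ be dual to $v$. The proof rests on the weight $e^{\delta W_r}$, where
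\begin{equation}\label{W}
W_r(t,k,\xi)=t^{\theta-1}\big(\la\xi+tk\ra-r\la\xi\ra\big),\qquad 0<\theta<1/p .
\end{equation}
The first term is a gliding analytic weight as in \cite{MV,GNR}. It gives $E$ a radius of analyticity that grows like $t^\theta$. The second term is negative, and it commutes with $E\cdot\nabla_v$, like the velocity filter of Klimas \cite{Kl}. Along free transport the sum decreases at a rate proportional to both $|k|$ and $|\xi|$. This allows a Cauchy--Kovalevskaya argument in the style of \cite{Ni}, and no separate analysis of echoes is needed.

Conservation laws control the plasma oscillations. In \cite{NWZ}, conservation of mass and momentum removes the low-frequency singularity from the nonlinear terms. We use conservation of charge for the same purpose, together with a linearized energy identity of the type found in \cite{KO}.

\section{Solving the linearized equation and the weighted setup}

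In this section we bound the linearized flow at a fixed frequency $k\ne0$, first in an energy norm and then with the weight \eqref{W}. Auxiliary lemmas are proved in the Appendix. Implicit constants never depend on $t,s,k$ or $r$. We write
\[
e=\frac k{|k|},\qquad[k]=\min(|k|,1),\qquad u=[k]^{-\alpha/2},\qquad\gamma=|k|u^{1-a}=\min(|k|^p,|k|).
\]

Let $\cH=L^2(\la v\ra^{2w}dv)^N$ with $w=(d+a+2)/2$, and denote its norm by $\|\cdot\|$. The Fourier transform $h\mapsto\tilde h$ in $v$ identifies $\cH$ with $H^w(\R^d_\xi)^N$. Functions of $\xi$ act on $\cH$ as Fourier multipliers. Define
\[
\varrho(h)=\sum_jq_j\int h_j\,dv=\sum_jq_j\tilde h_j(0),\qquad\|h\|_k=\|h\|+|k|^{-\alpha/2}|\varrho(h)| .
\]
By the Cauchy--Schwarz inequality, the marginal $P(z)=\sum_jq_j\int_{v\cdot e=z}h_j$ satisfies
\begin{equation}\label{marg}
\|\la z\ra^{(a+3)/2}P\|_{L^2}\lesssim\|h\| .
\end{equation}

\subsection{The density equation}

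The linearization of \eqref{eq} at frequency $k$ is
\[
\partial_th_j+ik\cdot v\,h_j+c_j\cE\,e\cdot\nabla\mu_j=0,\qquad\cE(t)=-i|k|^{1-\alpha}\varrho(h(t)).
\]
It generates a group $S_k(t)$ on $\cH$, because it is a bounded perturbation of the unitary group $S^0_k(t)=e^{-itk\cdot v}$. For $h(t)=S_k(t)h$ we have
\begin{equation}\label{rep}
e^{itk\cdot v}h_j(t)=h_j-c_jb_t(e\cdot v)\,e\cdot\nabla\mu_j,\qquad b_t(z)=\int_0^t\cE(s)e^{i|k|zs}ds .
\end{equation}
Hence $\varrho(t)=\varrho(h(t))$ solves
\begin{equation}\label{volt}
\varrho(t)+|k|^{2-\alpha}\int_0^t(t-s)\hat\mu((t-s)k)\varrho(s)\,ds=R(t),\qquad R(t)=\sum_jq_j\tilde h_j(tk)=\hat P(|k|t).
\end{equation}
Let $D(\zeta)=|k|^\alpha+\chi_e(\zeta)$. Lemma \ref{disp} gives constants $C_1\ge1$ and $c_0>0$ such that
\begin{align}
|D(\zeta)|&\ge u^{-2}/2&&\text{if }|\Im\zeta|\ge C_1u,\ \Re\zeta\ge-c_0,\label{D1}\\
|D(\zeta)|&\gtrsim\la\zeta\ra^{-a-2}&&\text{if }|\Im\zeta|\le C_1u,\ -c_0u^{1-a}\le\Re\zeta\le0.\label{D2}
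\end{align}
It also gives $|\chi_e(\zeta)|\lesssim\la\zeta\ra^{-2}$, and $D$ has no zero in $\Re\zeta\ge0$ by (H3). We take the Laplace transform of \eqref{volt} and invert it on the line $\Re\zeta=-c_0u^{1-a}$. This yields
\begin{equation}\label{green}
\varrho(t)=R(t)+\int_0^tG(t-s)R(s)\,ds,\qquad
|G(t)|=\frac{|k|}{2\pi}\Big|\int e^{|k|\zeta t}\frac{\chi_e(\zeta)}{D(\zeta)}d\zeta\Big|\lesssim u^{2a+1}\gamma e^{-c_0\gamma t}.
\end{equation}

\subsection{The energy estimate}

The bound \eqref{green} loses a power of $|k|$ at low frequency. The next estimate gives no decay, but it loses only a logarithm.

\begin{lemma}\label{energy}
For $t\ge0$ we have $\|S_k(t)h\|_k\lesssim\log^2(2u)\,\|h\|_k$.
\end{lemma}

\begin{proof}
{\bf Step 1.} \textit{The energy identity.} Let $J(t)=\int ze^{-i|k|zt}(P-b_t\mu_e')\,dz$. By \eqref{rep} we have $\partial_t\varrho=-i|k|J$, and so
\[
\partial_t\big(|k|^{-\alpha}|\varrho|^2\big)=-2\Re(\bar\cE J)=-2\Re\int z\,\overline{\partial_tb_t}\,(P-b_t\mu_e')\,dz .
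\]
Integration in time gives
\[
|k|^{-\alpha}|\varrho(t)|^2-\int z\mu_e'|b_t|^2dz=|k|^{-\alpha}|\varrho(0)|^2-2\Re\int z\bar b_tP\,dz .
\]
We use (H2) on the left, and \eqref{marg} with the Cauchy--Schwarz inequality on the right:
\[
|k|^{-\alpha}|\varrho(t)|^2+\int\la z\ra^{-a-1}|b_t|^2dz\lesssim\|h\|_k^2+\int_{|z|\le z_0}|b_t|^2dz .
\]
By (H1), $\|b_t(e\cdot v)\nabla\mu_j\|^2\lesssim\int\la z\ra^{-a-1}|b_t|^2dz$. In view of \eqref{rep}, it remains to bound $b_t$ in $L^2(|z|\le z_0)$.

{\bf Step 2.} \textit{The local bound.} By \eqref{green}, $\cE\in L^2(0,\infty)$. Thus $b_\infty\in L^2$ is defined, and \eqref{volt} gives
\[
b_\infty(z)=\frac{-iQ(z)}{D(-iz)},\qquad Q(z)=\int_0^\infty\hat P(\tau)e^{iz\tau}d\tau .
\]
The function $b_t$ is a Fourier projection of $b_\infty$ onto an interval. The kernel of this projection is bounded by $1/|z-z'|$, so
\begin{equation}\label{local}
\|b_t\|_{L^2(|z|\le z_0)}\lesssim\|b_\infty\|_{L^2(|z|\le2z_0)}+\sum_I\frac1Z\int_I|b_\infty|\,dz .
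\end{equation}
The sum runs over the intervals $I=\pm[Z,2Z]$ with $Z=2z_0,4z_0,\dots$. The first term is $O(\|h\|)$ by \eqref{D1} and \eqref{D2}, or directly by (H3).

On $I$ we write $Q=Q_1+Q_2$, by splitting $P$ at $|z'|=Z/2$. Then $Q_1(z)=i\int_{|z'|<Z/2}P(z')(z-z')^{-1}dz'$. Since $\int P=\varrho(0)$ and $\int|zP|\lesssim\|h\|$, we get from \eqref{marg} that
\[
\|Q_1\|_{L^\infty(I)}\lesssim Z^{-1}|\varrho(0)|+Z^{-2}\|h\|,\qquad\|Q_2\|_{L^2}\lesssim Z^{-(a+3)/2}\|h\| .
\]
Note that $u|\varrho(0)|\lesssim\|h\|_k$. By \eqref{D1}, the intervals with $Z\ge C_1u$ contribute $O(\|h\|_k)$ in total. On each of the others, \eqref{D3} gives
\[
\|1/D(-i\,\cdot)\|_{L^1(I)}\lesssim Z^3\log(2Z),\qquad\|1/D(-i\,\cdot)\|_{L^2(I)}\lesssim Z^{(a+5)/2}.
\]
Its contribution to \eqref{local} is therefore $O\big((Z|\varrho(0)|+\|h\|)\log(2Z)\big)$. There are $O(\log(2u))$ such intervals, and the lemma follows.
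\end{proof}

\subsection{The weighted estimate}

Fix $\theta\in(0,1/p)$ and put $L(t)=t^\theta$ and $r_0=(1-\theta)/4$. For $t\ge1$ and $r_0\le r\le2r_0$, all $\xi$-derivatives of $W_r$ of positive order are bounded uniformly, and $|\nabla_\xi W_r|\le2$. Moreover
\begin{equation}\label{Wprop}
\big|W_r(t,k,0)-|k|L(t)\big|\le1,\qquad W_r(t,k,\xi)\le W_r(t,k-l,\xi)+|l|L(t).
\end{equation}
We use Lemma \ref{mult} freely to compare weighted norms.

\begin{proposition}\label{lin}
There are $\delta_0,C_0>0$ with the following property. Let $0<\delta\le\delta_0$, $1\le s\le t$ and
\begin{equation}\label{adm}
r_0\le r\le r'\le\min\big(2r_0,\ r(t/s)^{\theta/2}\big).
\end{equation}
Then, with $Y=|k|(L(t)-L(s))$,
\begin{align}
\|e^{\delta W_r(t,k)}S^0_k(t-s)h\|&\lesssim e^{-\delta r_0Y/2}\|e^{\delta W_{r'}(s,k)}h\|,\label{lin0}\\
\|e^{\delta W_r(t,k)}S_k(t-s)h\|_k&\lesssim\Big(\frac s{[k]}\Big)^{C_0\delta}e^{-\delta r_0Y/4}\|e^{\delta W_{r'}(s,k)}h\|_k .\label{lin1}
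\end{align}
The implicit constants may depend on $\delta$.
\end{proposition}

\begin{proof}
{\bf Step 1.} \textit{Monotonicity along free transport.} For $s\le\tau\le t$ let $r(\tau)=\min(r',r(t/\tau)^{\theta/2})$. Then $r(s)=r'$, $r(t)=r$ and $-\tau\dot r(\tau)\le\theta r(\tau)/2$. Fix $\eta$ and put $\xi=\eta-\tau k$. Convexity of $\la\cdot\ra$ gives $\tau k\cdot\xi/\la\xi\ra\le\la\eta\ra-\la\xi\ra$. Therefore
\begin{align*}
\frac d{d\tau}W_{r(\tau)}(\tau,k,\eta-\tau k)
&\le-\tau^{\theta-2}\big[(1-\theta-r(\tau))\la\eta\ra+(\theta r(\tau)+\tau\dot r(\tau))\la\xi\ra\big]\\
&\le-\frac{\theta r_0}2\tau^{\theta-2}\big(\la\eta\ra+\la\xi\ra\big)\le-\frac{r_0}2|k|L'(\tau).
\end{align*}
Thus $\Phi(\tau,\xi)=W_{r(\tau)}(\tau,k,\xi)+\frac{r_0}2|k|L(\tau)$ satisfies
\begin{equation}\label{mono}
\Phi(\tau_2,\xi)\le\Phi\big(\tau_1,\xi+(\tau_2-\tau_1)k\big),\qquad s\le\tau_1\le\tau_2\le t .
\end{equation}
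Since $S_k^0(t-s)$ is the translation by $(t-s)k$ in $\xi$, this proves \eqref{lin0}.

{\bf Step 2.} \textit{An estimate with polynomial loss.} Let $\delta_0=\min(c_0/4,\lambda_1/2)$, with $\lambda_1$ from Lemma \ref{mult}. Suppose $\|e^{\delta_0\Phi(s)}h\|\le1$, and let $h(\tau)=S_k(\tau-s)h$. We apply the formulas above with initial time $s$. By the Sobolev embedding and \eqref{mono},
\[
|R(\tau)|\lesssim e^{-\delta_0\Phi(s,(\tau-s)k)}\le e^{-\delta_0\Phi(\tau,0)}.
\]
For $\tau'\le\tau$ we have $L(\tau)-L(\tau')\le\min(\tau-\tau',(\tau-\tau')^{1/p})$. Hence $|k|(L(\tau)-L(\tau'))\le1+\gamma(\tau-\tau')$, and \eqref{Wprop} gives
\[
\Phi(\tau,0)-\Phi(\tau',0)\le4+2\gamma(\tau-\tau').
\]
So \eqref{green} implies $e^{\delta_0\Phi(\tau,0)}|\varrho(\tau)|\lesssim u^{2a+1}$. Next,
\[
\tilde h_j(t,\xi)=\tilde h_j(s,\xi+(t-s)k)-c_j\int_s^t\cE(\tau)\,e\cdot\widehat{\nabla\mu_j}(\xi+(t-\tau)k)\,d\tau .
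\]
By \eqref{mono}, $\Phi(t,\xi)\le\Phi(\tau,0)+2\la\xi+(t-\tau)k\ra$. Also $\|e^{2\delta_0\la\xi\ra}\nabla\mu_j\|<\infty$ by Lemma \ref{mult}. We conclude that
\[
\|e^{\delta_0\Phi(t)}h(t)\|_k\lesssim u^{2a+3}\big(1+|k|(t-s)\big).
\]
The mean value theorem and $L(t)\le L(s)(1+Y/|k|)$ give $|k|(t-s)\lesssim sY(1+Y/|k|)^{1/\theta-1}$. The last display is therefore $O(A)$, where $A=(s(1+Y)/[k])^C$ and $C=C(\alpha,a,\theta)$.

{\bf Step 3.} \textit{Interpolation.} We use Stein's method \cite{St}. Let $T(\sigma)=e^{\sigma\Phi(t)}S_k(t-s)e^{-\sigma\Phi(s)}$, acting on $(\cH,\|\cdot\|_k)$. By Lemma \ref{energy}, Step 2 and Lemma \ref{mult},
\[
\|T(iy)\|\lesssim\la y\ra^{2\lceil w\rceil}\log^2(2u),\qquad\|T(\delta_0+iy)\|\lesssim\la y\ra^{2\lceil w\rceil}A .
\]
Let $\tilde h\in C_c^\infty$, and let $\psi\in C_c^\infty$ equal $1$ near $0$. The map $\sigma\mapsto e^{\sigma^2}\psi(\xi/M)T(\sigma)h$ is entire with values in $\cH$, and it is bounded for $0\le\Re\sigma\le\delta_0$. We apply the three lines theorem, let $M\to\infty$ and use density. This gives $\|T(\delta)\|\lesssim\log^2(2u)A^{\delta/\delta_0}$.

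Passing from $\Phi$ to $W$ produces the factor $e^{-\delta r_0Y/2}$, which absorbs the power of $1+Y$. Since $\log^2(2u)\lesssim_\delta[k]^{-\delta}$, we obtain \eqref{lin1}.
\end{proof}

\section{Norms and the contraction proposition}\label{sec3}

We now define the solution space and state the main nonlinear estimate. We translate time so that the data are given at $t=1$.

Let $\nu_0=\alpha/2-n\ge0$. Condition \eqref{range} is equivalent to $d+1+\beta-\nu_0>2p$. We can therefore choose $\nu>\nu_0$, $\theta<1/p$ and $0<\kappa\le\min(\nu,1)$ such that
\begin{equation}\label{par}
\theta(d+1+\beta-\nu)\ge2+3\kappa .
\end{equation}
Here $\nu$ and $\theta$ may be taken as close as we wish to $\nu_0$ and $1/p$. By \eqref{par}, $d+\beta-\nu>1$, and so $\nu<d$. Finally we fix $\delta\le\delta_0$ with $C_0\delta\le\min(\kappa/2,\nu-\nu_0)$.

For $r_0<r\le2r_0$ put $\bar r=r-r_0$ and
\[
\Omega(t,k,r)=\bar r\,\big(1+\bar r|k|L(t)\big)\,|k|^\nu\la kL(t)\ra^{d+1}.
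\]
We consider measurable maps $(t,k)\mapsto\hat g(t,k)\in\cH$, continuous in $t\ge1$ for each $k\neq0$. The Banach spaces $\cX\subset\cY$ are defined by the norms
\[
\|g\|_\cX=\sup_{t,k,r}\Omega\,\|e^{\delta W_r(t,k)}\hat g(t,k)\|_k,\qquad
\|g\|_\cY=\sup_{t,k,r}\Omega\,\|e^{\delta W_r(t,k)}\hat g(t,k)\| .
\]
For $f\in\cX$ set $\hat\rho=\varrho(\hat f)$ and $\hat E=-ik|k|^{-\alpha}\hat\rho$. Taking $r=2r_0$ and using \eqref{Wprop}, we find
\begin{equation}\label{Ebound}
|\hat E(t,k)|=|k|^{1-\alpha}|\hat\rho(t,k)|\lesssim\|f\|_\cX\,|k|^{\beta-\nu}\la kL(t)\ra^{-d-2}e^{-\delta|k|L(t)} .
\end{equation}
With this field, define
\begin{gather*}
\cN_j(s,k)=-\frac{c_j}{(2\pi)^d}\int\hat E(s,l)\cdot\nabla_v\hat g_j(s,k-l)\,dl,\\
\widehat{\cB(f,g)}(t,k)=\int_1^tS_k(t-s)\cN(s,k)\,ds,\qquad\hat f_{lin}(t,k)=S_k(t-1)\hat f_0(k).
\end{gather*}
Let $\cB^0$ be defined like $\cB$, with $S^0_k$ in place of $S_k$. A mild solution of \eqref{eq} is a solution of
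\begin{equation}\label{mild}
f=f_{lin}+\cB(f,f).
\end{equation}

\begin{proposition}\label{key}
We have $\|f_{lin}\|_\cX\lesssim[f_0]$ and
\[
\big\|[k]^{-\kappa/2}\cB(f,g)\big\|_\cX+\|\cB^0(f,g)\|_\cY\lesssim\|f\|_\cX\|g\|_\cY .
\]
\end{proposition}

We first deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1.} \textit{Existence and decay.} If $[f_0]$ is small, Proposition \ref{key} and the contraction principle give a unique solution of \eqref{mild} in a small ball of $\cX$. It satisfies $\|f\|_\cX\lesssim[f_0]$. Since $W_r$ can be negative, it is not evident that $\hat f$ is the Fourier transform of a function. Lemma \ref{classical} shows that it is the transform of a classical solution. From \eqref{Ebound} we get
\begin{equation}\label{Edecay}
\|\nabla^iE(t)\|_{L^\infty}\lesssim[f_0]L(t)^{-(d+\beta-\nu+i)},\qquad i=0,1 .
\end{equation}
If $\nu$ and $\theta$ are close enough to $\nu_0$ and $1/p$, then \eqref{Ebound} and \eqref{Edecay} imply \eqref{dec1} and \eqref{dec2}. By \eqref{par}, both $\|E\|_{L^\infty}$ and $t\|\nabla E\|_{L^\infty}$ are integrable in time.

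{\bf Step 2.} \textit{Oscillation of the field.} Assume $a\alpha<d+n-\beta$, that is, $d+1-\nu_0>2p$. We may then arrange that $\theta(d+1-\nu)=2+c$ with $c>0$. Let $\varphi(v)$ be a Schwartz function with compactly supported Fourier transform. Since $W_r\ge|k|L-2|\xi|-1$, we have
\begin{equation}\label{avg}
\Big\|\nabla_x^i\int f_j\varphi\,dv\Big\|_{L^\infty}\lesssim_\varphi[f_0]L^{-(d-\nu+i)},\qquad i=0,1.
\end{equation}
Choose a species with $\int\mu_j>0$. Take $\varphi=v\vartheta(v/M)$, where $\vartheta$ is real, $\vartheta(0)=1$ and $\hat\vartheta\in C_c^\infty$. As $M\to\infty$, the matrix $\int\varphi\otimes\nabla\mu_j$ tends to $-(\int\mu_j)\mathrm{Id}$. We fix $M$ so that it is invertible. Testing the $j$-th equation in \eqref{eq} with $\varphi$ gives
\[
c_j\Big(\int\varphi\otimes\nabla\mu_j\Big)E=-\partial_t\int f_j\varphi\,dv-\int(v\cdot\nabla_xf_j)\varphi\,dv+c_j\int f_j\,(E\cdot\nabla)\varphi\,dv .
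\]
By \eqref{avg} and $\|E\|_{L^\infty}\lesssim L^{-1}$, it follows that
\begin{equation}\label{osc}
E=\partial_tA+A',\qquad t|A|\lesssim[f_0]t^{-c},\qquad|\nabla A|+|A'|\lesssim[f_0]t^{-2-c}.
\end{equation}

{\bf Step 3.} \textit{Scattering.} Let $t'\ge t$, and let $(X,V)$ be the characteristic of any species $j$ that passes through $(x+t'v,v)$ at time $t'$. Then $|V|\lesssim\la v\ra$, and \eqref{osc} gives
\[
\frac d{d\tau}\big(V-c_jA(\tau,X)\big)=O\big([f_0]\la v\ra\tau^{-2-c}\big).
\]
Hence $|V(\tau)-v|\lesssim[f_0]\la v\ra\tau^{-1-c}$ for $\tau\le t'$, and
\[
|X(t)-x-tv|+t|V(t)-v|\lesssim[f_0]\la v\ra t^{-c}.
\]
Since $\tau\|\nabla E(\tau)\|_{L^\infty}$ is integrable, Gronwall's inequality shows that any two characteristics satisfy
\[
|X_1(1)-X_2(1)|+|V_1(1)-V_2(1)|\lesssim|X_1(t)-X_2(t)|+t|V_1(t)-V_2(t)| .
\]
The function $\mu_j+f_j$ is constant along characteristics, and it is bounded and Lipschitz at time $1$. Therefore
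\[
|f_j(t',x+t'v,v)-f_j(t,x+tv,v)|\lesssim[f_0]\la v\ra t^{-c}.
\]
Letting $t'\to\infty$ and undoing the time translation gives \eqref{scat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Here $p=1$, $n=0$ and $\nu_0=\alpha/2$. We first fix $\kappa\le\min(\alpha/2,1)$ with $3\kappa<d-\alpha$. We then choose $\nu\le\nu_0+\kappa/4$ and $\theta<1$ so that \eqref{par} holds and $\theta(d/2+\kappa/4)>d/2$. By Proposition \ref{key}, the density of $\cB(f,f)$ is bounded by
\[
C[f_0]^2|k|^{\nu_0-\nu+\kappa/2}\la kL\ra^{-d-2}.
\]
Its $L^2_k$ norm is $O([f_0]^2L^{-d/2-\kappa/4})$, which is an admissible error.

For the linear part we return to the original time and integrate by parts twice, as in \cite{NWZ}. Let $\omega=|k|^\beta$, $y=e^{|k|t}\hat\rho_{lin}$ and $Z=e^{|k|t}R$. Then \eqref{volt} becomes $y+\omega^2\int_0^t(t-s)y(s)\,ds=Z$, so
\[
y(t)=\hat\rho_0\cos\omega t+\frac1\omega\Big(Z'(0)\sin\omega t+\int_0^t\sin(\omega(t-s))Z''(s)\,ds\Big).
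\]
Recall that $R(t)=\hat P(|k|t)$. By \eqref{marg} and \eqref{data}, $\|e^{\lambda_1\la\tau\ra}\hat P\|_{H^2}\lesssim[f_0]e^{-\lambda_1|k|}$. Since $|k|/\omega=|k|^{\alpha/2}$, we obtain
\[
|\hat\rho_{lin}-\hat\rho_0e^{-|k|t}\cos\omega t|\lesssim[f_0]|k|^{\alpha/2}e^{-\lambda_1|k|t/2}.
\]
Finally $|\hat\rho_0(k)-\iint f_0|\lesssim[f_0]|k|$. Taking $L^2_k$ norms completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
{\bf Step 1.} \textit{The linear term.} We have $W_r(1,k,\xi)\le|k|+\la\xi\ra$ and $\delta\le\lambda_1/2$. So \eqref{data} gives
\[
\|e^{\delta W_r(1,k)}\hat f_0(k)\|_k\lesssim[f_0][k]^{-\nu_0}e^{-\lambda_1|k|/2}.
\]
We apply \eqref{lin1} with $s=1$ and $r'=r$. Since $C_0\delta\le\nu-\nu_0$, we get, for some $c>0$,
\[
\|e^{\delta W_r(t,k)}\hat f_{lin}(t,k)\|_k\lesssim[f_0][k]^{-\nu}e^{-c|k|L(t)}.
\]
Hence $\|f_{lin}\|_\cX\lesssim[f_0]$.

{\bf Step 2.} \textit{The source.} Assume $\|f\|_\cX=\|g\|_\cY=1$. The source carries no charge: $\varrho(\cN)=0$, because $\cN$ is a divergence in $v$. Its weighted norms $\|\cdot\|_k$ and $\|\cdot\|$ therefore agree, and the singular factor $|k|^{-\alpha/2}$ does not appear.

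Let $r_0<r'\le2r_0$ and $r''=r_0+\bar r'/2$. Lemma \ref{mult}(b) with $\sigma=\delta\bar r's^{\theta-1}/2$ gives
\[
\|e^{\delta W_{r'}(s,k)}\nabla_v\hat g(s,k)\|\lesssim\frac{s^{1-\theta}}{\bar r'}\|e^{\delta W_{r''}(s,k)}\hat g(s,k)\|\lesssim\frac{s^{1-\theta}}{(\bar r')^2}|k|^{-\nu}\la kL(s)\ra^{-d-1}.
\]
We use this at frequency $k-l$, together with \eqref{Wprop} and \eqref{Ebound}. The factors $e^{\pm\delta|l|L(s)}$ cancel. Writing $L=L(s)$ and applying Lemma \ref{conv} after rescaling, we obtain
\begin{align}
\|e^{\delta W_{r'}(s,k)}\cN(s,k)\|_k
&\lesssim\frac{s^{1-\theta}}{(\bar r')^2}\int\frac{|l|^{\beta-\nu}}{\la lL\ra^{d+2}}\frac{|k-l|^{-\nu}}{\la(k-l)L\ra^{d+1}}\,dl\notag\\
&\lesssim\frac{s^{1-\theta}L^{-(d+\beta-\nu)}}{(\bar r')^2}\frac{\min(1,|k|L)^\kappa}{|k|^\nu\la kL\ra^{d+1}}
\lesssim\frac{s^{-1-2\kappa}}{(\bar r')^2}\frac{[k]^\kappa}{|k|^\nu\la kL\ra^{d+1}}.\label{source}
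\end{align}
The last step uses \eqref{par} and $\min(1,|k|L)\le s[k]$.

{\bf Step 3.} \textit{The time integral.} Fix $t,k,r$ and put $K=|k|L(t)$. For each $s$, let $r'$ be the largest value allowed by \eqref{adm}. Then
\[
\bar r'\gtrsim\bar r+\frac{t-s}t,\qquad Y\ge\theta K\frac{t-s}t,\qquad\la kL(t)\ra\le\la kL(s)\ra(1+Y).
\]
We combine \eqref{lin1}, \eqref{source} and $C_0\delta\le\kappa/2$. For some $c>0$,
\[
|k|^\nu\la K\ra^{d+1}\|e^{\delta W_r(t,k)}\widehat{\cB(f,g)}(t,k)\|_k
\lesssim[k]^{\kappa/2}\int_1^t\frac{e^{-cK(t-s)/t}}{(\bar r+(t-s)/t)^2}\frac{ds}{s^{1+\kappa}} .
\]
The range $s\le t/2$ contributes $O(e^{-cK/2})$ to the integral. The range $s\ge t/2$ contributes at most a multiple of
\[
\int_0^{1/2}\frac{e^{-cK\tau}}{(\bar r+\tau)^2}\,d\tau\lesssim\min\Big(\frac1{\bar r},\frac1{\bar r^2K}\Big).
\]
Both contributions are $O\big(\bar r^{-1}(1+\bar rK)^{-1}\big)$. This is the required bound for $\cB$. The bound for $\cB^0$ follows in the same way from \eqref{lin0}.
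\end{proof}

\section{Appendix}

We collect here the auxiliary results used above.

\begin{lemma}[The dispersion function]\label{disp}
Assume (H1)--(H3). Then $|\chi_e(\zeta)|\lesssim\la\zeta\ra^{-2}$ for $\Re\zeta\ge-\lambda/4$, and \eqref{D1} and \eqref{D2} hold. After enlarging $z_0$, each interval $I=\pm[Z,2Z]$ with $Z\ge z_0$ contains a point $z_I$ such that
\begin{equation}\label{D3}
|D(-iz)|\gtrsim Z^{-3}\big(|z-z_I|+Z^{1-a}\big),\qquad z\in I .
\end{equation}
Moreover, (H3) follows from (H1) if $\mu$ is radial and $\mu_e'<0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
By (H1), $|\mu_e^{(i)}(z)|\lesssim\la\Re z\ra^{-1-a-i}$ for $|\Im z|<\lambda$ and $i\le2$. Since $a\ge1$, the functions $\la z\ra^2\mu_e'$ and $\la z\ra^3\mu_e''$ are square integrable on horizontal lines. Put $g_i(\tau)=\tau^i\hat\mu(\tau e)$. By Plancherel's theorem,
\[
\cosh(\lambda\tau/2)g_1\in H^2(\R),\qquad\cosh(\lambda\tau/2)g_2\in H^3(\R),
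\]
with continuous dependence on $e$. Integration by parts gives, for $\Re\zeta\ge-\lambda/4$,
\[
\chi_e(\zeta)=\frac1{\zeta^2}\Big(\hat\mu(0)+\int_0^\infty e^{-\zeta\tau}g_1''\,d\tau\Big),\qquad
\chi_e'(\zeta)=-\frac1{\zeta^3}\Big(2\hat\mu(0)+\int_0^\infty e^{-\zeta\tau}g_2'''\,d\tau\Big).
\]
Hence $|\chi_e|\lesssim\la\zeta\ra^{-2}$ and $|\chi_e'|\lesssim\la\zeta\ra^{-3}$. The first bound implies \eqref{D1}, because $|k|^\alpha\ge u^{-2}$.

For $\Re\zeta>0$ we have $\chi_e(\zeta)=-i\int\mu_e'(z)(\zeta+iz)^{-1}dz$. The Plemelj formula gives $\Im D(-iz)=-\pi\mu_e'(z)$. Using (H2) for $|z|\ge z_0$, and (H3) with compactness for $|z|\le z_0$, we get $|D(-iz)|\gtrsim\la z\ra^{-a-2}$. If $|z|\le C_1u$, moving $\Re\zeta$ by at most $c_0u^{1-a}$ changes $D$ by
\[
O\big(c_0u^{1-a}\la z\ra^{-3}\big)=O\big(c_0\la z\ra^{-a-2}\big).
\]
This proves \eqref{D2} for small $c_0$.

By the Riemann--Lebesgue lemma, $\partial_zD(-iz)=(2\hat\mu(0)+o(1))z^{-3}$ as $|z|\to\infty$. This is uniform in $e$, since the functions $g_2'''$ form a compact set in $L^1$. So $\Re D(-iz)$ is monotone on $I$, with slope $\gtrsim Z^{-3}$ in absolute value. Let $z_I$ minimize $|\Re D(-iz)|$ on $I$. Together with $|\Im D(-iz)|\gtrsim Z^{-a-2}$, this gives \eqref{D3}.

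In the radial case, $\chi_e(\zeta)=\int(-z\mu_e')(\zeta^2+z^2)^{-1}dz$ for $\Re\zeta>0$. This is positive for real $\zeta$, also in the limit $\zeta\to0$, and it is not real otherwise. On the rest of the imaginary axis, $\Im\chi_e\ne0$ by the Plemelj formula.
\end{proof}

\begin{lemma}[Multipliers and data]\label{mult}
(a) Let $\Psi(\xi)$ be real, with $|\nabla^i\Psi|\le C$ for $1\le i\le\lceil w\rceil$. Then, for $\sigma\in\mathbb C$,
\[
\|e^{\sigma\Psi}h\|\lesssim_C\la\sigma\ra^{\lceil w\rceil}\sup_\xi|e^{\sigma\Psi(\xi)}|\,\|h\|,
\]
and the same holds for $\|\cdot\|_k$.

(b) For $0<\sigma\le1$ we have $\|e^{-\sigma\la\xi\ra}\nabla_vh\|\lesssim\sigma^{-1}\|h\|$.

(c) With $\lambda_1=\lambda/(2\sqrt d)$, we have $\|e^{\lambda_1\la\xi\ra}\nabla\mu_j\|<\infty$ and
\begin{equation}\label{data}
\|e^{\lambda_1\la\xi\ra}\hat f_0(k)\|+[k]^{-n}|\hat\rho_0(k)|\lesssim[f_0]e^{-\lambda_1|k|}.
\end{equation}
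\end{lemma}

\begin{proof}
A function with bounded derivatives up to order $\lceil w\rceil$ is a bounded multiplier on $H^w$. Also $\varrho(e^{\sigma\Psi}h)=e^{\sigma\Psi(0)}\varrho(h)$. This gives (a) and (b).

For (c), note that $\la v\ra^{w-d-a-1}\in L^2$. Shifting contours, we get $\|e^{y\cdot k+y'\cdot\xi}\hat f_0(k)\|\lesssim[f_0]$ for $|y|,|y'|\le\lambda/2$. Take $y=\lambda_1e$, and sum over the $2d$ points $y'$ of length $\lambda/2$ on the coordinate axes. Then apply (a) with
\[
\Psi=\lambda_1\la\xi\ra-\log\sum_i\cosh(\lambda\xi_i/2),
\]
which is bounded above. The same argument applies to $\nabla\mu_j$. For neutral data we use in addition that $|\hat\rho_0(k)|\le|k|\int|x\rho_0|\,dx$.
\end{proof}

\begin{lemma}[A convolution estimate]\label{conv}
Let $\beta\le1$, $0<\kappa\le\nu<d$ and $\kappa<d+\beta-\nu$. Then
\[
\int_{\R^d}\frac{|l|^{\beta-\nu}}{\la l\ra^{d+2}}\frac{|k-l|^{-\nu}}{\la k-l\ra^{d+1}}\,dl\lesssim\frac{[k]^\kappa}{|k|^\nu\la k\ra^{d+1}} .
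\]
\end{lemma}

\begin{proof}
Both factors in the integrand are integrable. Let $|k|\ge1$. The first factor is $O(|k|^{-\nu-d-1})$ when $|l|\ge|k|/2$, and the second one is when $|l|\le|k|/2$.

Let $|k|\le1$. The region $|k-l|\le|k|/2$ contributes $O(|k|^{d+\beta-2\nu})$, which is $O(|k|^{\kappa-\nu})$. Elsewhere $|k-l|\gtrsim|k|+|l|$, so $|k-l|^{-\nu}\lesssim|k|^{\kappa-\nu}|l|^{-\kappa}$. The remaining integral converges.
\end{proof}

\begin{lemma}[Mild solutions are classical]\label{classical}
Let $f\in\cX$ solve \eqref{mild}, with $\|f\|_\cX$ small. Then $\hat f$ is the Fourier transform of a classical solution of \eqref{eq}.
\end{lemma}

\begin{proof}
By uniqueness, $\hat f(t,-k)=\overline{\hat f(t,k)}$, so $E$ is real. By \eqref{Ebound}, $E$ is continuous in $t$, and it is bounded and holomorphic in $|\Im x|<\delta$.

Let $\cT=\cB^0(f,\cdot)$. By Proposition \ref{key}, its norm on $\cY$ is at most $1/2$. For each $k$, the formula \eqref{mild} is equivalent to $f=f^{(0)}+\cT f$, where
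\[
\hat f^{(0)}_j(t)=S_k^0(t-1)\hat f_{j,0}-c_j\int_1^tS^0_k(t-s)\hat E(s)\cdot\nabla\mu_j\,ds .
\]
Thus $f^{(0)}\in\cY$. The series $\sum_{m\ge0}\sigma^m\cT^mf^{(0)}$ converges in $\cY$ for $|\sigma|<2$, and its sum is $f$ at $\sigma=1$.

Now keep $E$ fixed, and solve the transport equation
\[
\partial_tf^\sigma_j+v\cdot\nabla_xf_j^\sigma+\sigma c_jE\cdot\nabla_vf^\sigma_j=-c_jE\cdot\nabla\mu_j,\qquad f^\sigma|_{t=1}=f_0,
\]
along the characteristics $\ddot X=\sigma c_jE(s,X)$. Fix $T>1$. For complex $\sigma$ near $[0,1]$ and complex $(x,v)$ near $\R^{2d}$, Gronwall's inequality keeps the characteristics in the strips of analyticity up to time $T$. The size of these neighborhoods depends on $T$ but not on $\Re x$ or $\Re v$. Hence $f^\sigma$ is holomorphic there in $(\sigma,x,v)$, and $|f^\sigma|\lesssim_T\la\Re v\ra^{-d-2}$.

The Taylor coefficients $f^{[m]}$ of $f^\sigma$ at $\sigma=0$ satisfy
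\[
(\partial_t+v\cdot\nabla_x)f_j^{[m]}=-c_jE\cdot\nabla_vf_j^{[m-1]},\qquad f^{[m]}|_{t=1}=0,\qquad m\ge1.
\]
By induction on $m$, the terms $\cT^mf^{(0)}$ are integrable in $(k,\xi)$ against every polynomial weight, uniformly for $t\le T$. Their inverse Fourier transforms are therefore smooth in $(x,v)$ and solve the same recursion. So they equal $f^{[m]}$.

Pair $f^\sigma(t)$ and the series with a function whose Fourier transform lies in $C_c^\infty(\R^{2d})$. The two pairings are holomorphic near $[0,1]$ and agree near $0$. Hence they agree at $\sigma=1$, and $\hat f$ is the Fourier transform of $f^1$.

Finally, take test functions $\vartheta_1(x)\vartheta(v/M)$ with $\vartheta(0)=1$, and let $M\to\infty$. We have $|f^1|\lesssim_T\la v\ra^{-d-2}$, and $\|\hat f(t,k)\|_{L^1_v}\lesssim_T|k|^{-\nu}$ for bounded $k$. By dominated convergence, the charge density of $f^1$ has Fourier transform $\varrho(\hat f)$. Thus $E$ is the field generated by $f^1$, and $f^1$ solves \eqref{eq}.
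\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BD} C. Bardos and P. Degond, Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{BMM16} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016).
\bibitem{BMM18} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, Comm. Pure Appl. Math. 71 (2018).
\bibitem{BMM22} J. Bedrossian, N. Masmoudi and C. Mouhot, Linearized wave-damping structure of Vlasov--Poisson in $\R^3$, arXiv:2007.08580.
\bibitem{CJ} Y.-P. Choi and I.-J. Jeong, Well-posedness and singularity formation for Vlasov--Riesz system, arXiv:2201.12988.
\bibitem{Fe} A. L. Fetter, Electrodynamics and thermodynamics of a classical electron surface layer, Phys. Rev. B 10 (1974).
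\bibitem{GS} R. Glassey and J. Schaeffer, Time decay for solutions to the linearized Vlasov equation, Transport Theory Statist. Phys. 23 (1994).
\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, Landau damping for analytic and Gevrey data, Math. Res. Lett. 28 (2021).
\bibitem{HNR1} D. Han-Kwan, T. T. Nguyen and F. Rousset, Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates, Ann. PDE 7 (2021).
\bibitem{HNR2} D. Han-Kwan, T. T. Nguyen and F. Rousset, On the linearized Vlasov--Poisson system on the whole space around stable homogeneous equilibria, Comm. Math. Phys. 387 (2021).
\bibitem{HNX} L. Huang, Q.-H. Nguyen and Y. Xu, Nonlinear Landau damping for the 2d Vlasov--Poisson system with massless electrons around Penrose-stable equilibrium, SIAM J. Math. Anal.
\bibitem{HK} W. Huang and H. Kwon, Scattering of the Vlasov--Riesz system in three dimensions, preprint (2024).
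\bibitem{HX} W. Huang and M. Xie, A common structure for modified scattering: Vlasov--Riesz, Hartree, and their coupling, arXiv:2610.02643.
\bibitem{IN} A. D. Ionescu and Q.-H. Nguyen, Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D, arXiv:2609.28251.
\bibitem{IPWW1} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium, arXiv:2205.04540.
\bibitem{IPWW2} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, On the stability of homogeneous equilibria in the Vlasov--Poisson system on $\R^3$, arXiv:2305.11166.
\bibitem{Kl} A. J. Klimas, A method for overcoming the velocity space filamentation problem in collisionless plasma model solutions, J. Comput. Phys. 68 (1987).
\bibitem{KO} M. D. Kruskal and C. R. Oberman, On the stability of plasma in static equilibrium, Phys. Fluids 1 (1958).
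\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, Invent. Math. 105 (1991).
\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, Acta Math. 207 (2011).
\bibitem{NWZ} Q.-H. Nguyen, D. Wei and Z. Zhang, A new proof of nonlinear Landau damping for the 3D Vlasov--Poisson system near Poisson equilibrium, arXiv:2411.18408.
\bibitem{Ng} T. T. Nguyen, Landau damping and survival threshold, arXiv:2305.08672.
\bibitem{Ni} T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977).
\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992).
\bibitem{St} E. M. Stein, Interpolation of linear operators, Trans. Amer. Math. Soc. 83 (1956).
\bibitem{WXX} Y. Wang, M. Xiao and H. Xiong, Nonlinear Landau damping for the two-species screened Vlasov--Poisson system with large initial distributions, arXiv:2603.16767.
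\bibitem{Max} Nonlinear Landau damping near a Maxwellian for the Vlasov--Poisson system in $\R^3$, preprint, arXiv:2612.46605.
\end{thebibliography}
\end{document}
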